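# Smallest Description Logic Proofs Cannot Be Approximated: Tight Bounds for EL, ELI and Monotone Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alrabbaa, Baader, Borgwardt, Koopmann and Kovtunova showed that deciding whether an entailment has a proof of a given size is NP-complete for the ELK calculus for EL, and NExpTime-complete for the standard calculus for ELI. We strengthen both results to essentially optimal inapproximability. For an EL ontology of size $N$, it is NP-hard to distinguish minimum proof size at most $N^{\varepsilon}$ from at least $N^{2-\varepsilon}$, although saturation always gives size $O(N^2)$. For ELI, approximation within $2^{N^{1-\varepsilon}}$ is NExpTime-hard. The main step shows that Minimum Monotone Satisfying Assignment on AND/OR circuits of size $N$ is NP-hard to approximate within $N^{1-\varepsilon}$. Previous NP-hardness factors for that problem were $N^{o(1)}$. The factor $N^{1-\varepsilon}$ also follows for smallest justifications and shortest Horn resolution refutations.

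## 1. Introduction

Let $\mathcal T$ be a TBox of size $N$ that entails a subsumption $\eta$. Write $\mathrm{opt}(\mathcal T,\eta)$ for the least number of vertices of a proof of $\eta$ in a given calculus.

### Previous results

Alrabbaa et al. [1] studied the problem of deciding whether $\mathrm{opt}(\mathcal T,\eta)\le q$. It is NP-complete for ELK. For ELI it is NP-complete with $q$ in unary and NExpTime-complete with $q$ in binary. For tree proofs, the problem is in P for ELK and NP-complete for ELI with unary $q$. The remaining case, tree proofs for ELI with binary $q$, was later shown PSpace-complete [2]. The size problem for *justifications*, the minimal subsets of $\mathcal T$ entailing $\eta$, is NP-complete [7]. All these results concern exact optimization.

The best approximation lower bounds I know come from *Minimum Monotone Satisfying Assignment* (MMSA): satisfy an AND/OR circuit with as few true inputs as possible.

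- Alekhnovich, Buss, Moran and Pitassi [3] reduced MMSA to minimum proof length in many systems, including Horn resolution. With the work of Dinur and Safra [11], this gives NP-hardness within $2^{(\log N)^{1-o(1)}}$, which transfers routinely to ELK. The PCPs of [10] give $N^{1/(\log\log N)^{O(1)}}$; see [14]. Both factors are $N^{o(1)}$.
- Under an average-case conjecture on planted dense subgraphs, Charikar, Naamad and Wirth [8] obtained hardness $N^{1/3-\varepsilon}$ for circuits of size $N$. Chlamtáč, Makarychev and Vakilian [9] sketched an $N^{1-\varepsilon}$ integrality gap.
- Umans [18] proved polynomial NP-hardness for a semantic variant, where the circuit accepts a monotone set but may contain negations. Such circuits do not translate gate by gate into Horn rules.

See [13] for a recent account of MMSA.

### New results

Fix any $\varepsilon>0$. All reductions are deterministic, and all instances satisfy $\mathcal T\models\eta$.

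**Theorem 1 (EL).** For the ELK calculus, it is NP-hard to distinguish $\mathrm{opt}(\mathcal T,\eta)\le N^\varepsilon$ from $\mathrm{opt}(\mathcal T,\eta)\ge N^{2-\varepsilon}$.

**Theorem 2 (a lower bound for every calculus).** For EL TBoxes without roles, it is NP-hard to distinguish the following cases:

- $\eta$ has an ELK proof of size at most $N^\varepsilon$;
- every subset of $\mathcal T$ that entails $\eta$ has at least $N^{1-\varepsilon}$ axioms.

Smallest justifications, and shortest resolution refutations of Horn formulas, are NP-hard to approximate within $N^{1-\varepsilon}$.

**Theorem 3 (ELI).** For the ELI calculus:

(a) There is a constant $C$ such that it is NP-hard to distinguish instances having a tree proof of size at most $N^C$ from instances with $\mathrm{opt}(\mathcal T,\eta)\ge2^{N/C}$.

(b) Given $q$ in binary, it is NExpTime-hard to distinguish $\mathrm{opt}(\mathcal T,\eta)\le q$ from $\mathrm{opt}(\mathcal T,\eta)\ge q\cdot2^{N^{1-\varepsilon}}$.

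These theorems strengthen every NP-hardness and NExpTime-hardness result of [1]. Theorems 1 and 2 rest on the following result about circuits.

A *monotone circuit* $F$ consists of input nodes and binary AND and OR gates, with one output node. Its size $|F|$ is its number of nodes. We identify an assignment with its set of true inputs, and write $\mathrm{wt}(F)$ for the least size of a satisfying set.

A *certificate* is a set of nodes that contains the output, both children of each of its AND gates, and at least one child of each of its OR gates. Write $\mathrm{cert}(F)$ for the least size of a certificate. Clearly $\mathrm{wt}(F)\le\mathrm{cert}(F)$.

**Theorem 4 (circuits).** For monotone circuits $F$ of size $N$, it is NP-hard to distinguish $\mathrm{cert}(F)\le N^\varepsilon$ from $\mathrm{wt}(F)\ge N^{1-\varepsilon}$.

The exponents are optimal, since trivial algorithms nearly match them:

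| Problem | Previous hardness | This paper | Trivial ratio |
|---|---|---|---|
| ELK proofs (NP-hardness) | $N^{o(1)}$ | $N^{2-\varepsilon}$ | $O(N^2)$ |
| MMSA, justifications, Horn resolution (NP-hardness) | $N^{o(1)}$ | $N^{1-\varepsilon}$ | $O(N)$ |
| ELI proofs (NExpTime-hardness) | exact optimum | $2^{N^{1-\varepsilon}}$ | $2^{O(N)}$ |

### Method and credit

Following Umans [18], we encode a SAT assignment by neighbourhoods in a disperser, so that a small input set contains few encodings. The difficulty is to recover the encoded assignments *without negation*.

We recover them one bit at a time. Surviving prefixes are stored in a hash table, and a collision can only cause false acceptance. We then take the AND over a family of hash functions, one of which has no collisions. This is Lemma 5, the main new step. Composing the resulting circuit with itself makes its polynomial overhead negligible. Theorems 1, 2 and 4 use no PCP theorem.

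Taking an AND over a perfect hash family is an idea of Marx [16]. Lin and Zheng [15] combine hashing with list recovery in the parameterized setting. Hashing modulo primes is classical [12], and self-composition of monotone instances is used in [3].

## 2. Preliminaries

We use the standard syntax and semantics of EL and ELI. The size of a TBox is its number of occurrences of names and constructors. Goals are inclusions between concept names of the TBox.

As in [1], a *proof* is a finite acyclic hypergraph labelled by sentences. Its leaves are axioms, its hyperedges are rule instances, and its unique sink is the goal. Any derivation listing $s$ sentences, one of which is the goal, yields a proof with at most $s$ vertices.

**The ELK calculus.** Both sides of every sentence must be $\top$ or subconcepts of $\mathcal T$, so there are $O(N^2)$ sentences. The rules are:

- $R_0,R_\top$: derive $C\sqsubseteq C$ and $C\sqsubseteq\top$.
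- $R_\sqsubseteq$: from $C\sqsubseteq D$ and $D\sqsubseteq E$, derive $C\sqsubseteq E$.
- $R_\sqcap^-$: from $C\sqsubseteq D\sqcap E$, derive $C\sqsubseteq D$ and $C\sqsubseteq E$.
- $R_\sqcap^+$: from $C\sqsubseteq D$ and $C\sqsubseteq E$, derive $C\sqsubseteq D\sqcap E$.
- $R_\exists$: from $C\sqsubseteq\exists r.D$ and $D\sqsubseteq E$, derive $C\sqsubseteq\exists r.E$.

In [2], the second premise of $R_\sqsubseteq$ is replaced by the side condition $D\sqsubseteq E\in\mathcal T$. Our arguments apply to both versions.

**The ELI calculus.** Here $K,L,M$ are conjunctions of names, treated as sets. Further, $A$ is a name, $r$ is a role or inverse role, and $C$ has the form $A$, $\exists r.L$ or $\forall r.A$.

- CR1: derive $K\sqsubseteq A$ for $A\in K$.
- CR2: from $M\sqsubseteq A$ for all $A\in K$, and $K\sqsubseteq C$, derive $M\sqsubseteq C$.
- CR3: from $M\sqsubseteq\exists r.L$ and $L\sqsubseteq\forall r^-.A$, derive $M\sqsubseteq A$.
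- CR4: from $L\sqsubseteq\exists r.M$ and $L\sqsubseteq\forall r.A$, derive $L\sqsubseteq\exists r.(M\sqcap A)$.

In CR1 and CR2, the left side of the conclusion must already appear in an axiom or a derivable sentence. There are $2^{O(N)}$ sentences. Both calculi are sound.

We use two published results. The second is needed only for Theorem 3(b).

**Theorem A (dispersers; Ta-Shma, Umans and Zuckerman [17]).** There is a constant $c\ge1$ with the following property. For every $n\ge2$ and every power of two $K\le2^n$, there is a map
$$\Gamma:\{0,1\}^n\times[D]\to[M],\qquad D\le n^c,\quad M\ge K/n^c,$$
uniformly computable in time $\mathrm{poly}(n)$, such that $|\Gamma(U\times[D])|\ge M/2$ whenever $|U|\ge K$.

The last property implies $M\le2KD$.

**Theorem B (Babai, Fortnow and Lund [6]; see [4, Chapter 11]).** Every language in NExpTime has a randomized polynomial-time verifier that makes nonadaptive queries to a binary proof string. For an input in the language, some string is accepted with probability 1. For any other input, every string is accepted with probability at most $1/2$.

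## 3. Monotone circuits

### 3.1 Breadth-first search without negation

For $1\le i\le n$, let $T_i$ be a circuit built from AND, OR and constants. Its inputs are variables $x_1,\dots,x_M$ and literals $u_1,\neg u_1,\dots,u_i,\neg u_i$. For $X\subseteq[M]$, let $L_0(X)$ contain just the empty string, and define
$$L_i(X)=\{vb: v\in L_{i-1}(X),\ b\in\{0,1\},\ T_i(vb,X)=1\}.$$

**Lemma 5.** Given $T_1,\dots,T_n$ and $K\ge1$, one can construct in time $\mathrm{poly}(n,K,M,\sum_i|T_i|)$ a monotone circuit $H$ on $x_1,\dots,x_M$, possibly with constants, such that for every $X$:

1. If $L_n(X)\ne\emptyset$, then $H(X)=1$.
2. If $L_n(X)=\emptyset$ and $|L_i(X)|\le K$ for all $i$, then $H(X)=0$.

*Proof.* Fix a prime $p$. For a binary string $u$, let $[u]\in\mathbb Z_p$ be its value modulo $p$. The empty string has value 0, and $[vb]=2[v]+b$.

For each level $i$ and cell $a\in\mathbb Z_p$, we build a gate $\alpha_i^a$, intended to say that the cell holds a surviving string. For $1\le j\le i$ and $b\in\{0,1\}$, we also build a gate $\beta_i^a(j,b)$, intended to say that a candidate in the cell has $j$th bit $b$.

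Set $\alpha_0^0=1$, and $\alpha_0^a=0$ for $a\ne0$. For $i\ge1$, set
$$\beta_i^a(j,b)=\bigvee_{\substack{a'\in\mathbb Z_p,\ b'\in\{0,1\}\\2a'+b'=a}}\bigl(\alpha_{i-1}^{a'}\wedge\beta_{i-1}^{a'}(j,b)\bigr)\qquad(j<i),$$
$$\beta_i^a(i,b)=\bigvee_{a':\,2a'+b=a}\alpha_{i-1}^{a'},$$
$$\alpha_i^a=\bigl(\beta_i^a(i,0)\vee\beta_i^a(i,1)\bigr)\wedge T_i[\beta_i^a].$$
Here $T_i[\beta_i^a]$ is a copy of $T_i$ with $u_j$ replaced by $\beta_i^a(j,1)$ and $\neg u_j$ replaced by $\beta_i^a(j,0)$. No negations remain.

Let $H_p=\bigvee_a\alpha_n^a$, and let $H$ be the AND of $H_p$ over the first $2n^2K^2$ primes. These primes are bounded by $\mathrm{poly}(n,K)$, so the time bound holds.

Fix $X$ and write $L_i=L_i(X)$. Let $C_i=\{vb:v\in L_{i-1},\ b\in\{0,1\}\}$ be the set of *candidates* at level $i$. Note that $L_i\subseteq C_i$.

*Part 1.* For every $p$, we show by induction on $i$ that:

- if $u\in C_i$, then $\beta_i^{[u]}(j,u_j)=1$ for all $j\le i$;
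- if $u\in L_i$, then $\alpha_i^{[u]}=1$.

The second assertion holds at level 0. For $u=vb\in C_i$, the first follows from the induction hypothesis by taking $a'=[v]$ in the definitions. Thus every literal true under $u$ is replaced by a true gate in $T_i[\beta_i^{[u]}]$. If $u\in L_i$, monotonicity gives $T_i[\beta_i^{[u]}]=1$, and so $\alpha_i^{[u]}=1$.

Hence $L_n\ne\emptyset$ implies $H_p(X)=1$ for every $p$.

*Part 2.* Each $C_i$ has at most $2K$ elements. There are therefore fewer than $2nK^2$ unordered pairs of distinct candidates on a common level. The values of such a pair differ by a positive integer below $2^n$, which has fewer than $n$ prime divisors. So one of our primes makes $u\mapsto[u]$ injective on every $C_i$.

For this prime, we show by induction that
$$\beta_i^a(j,b)=1\iff\text{some }u\in C_i\text{ has }[u]=a\text{ and }u_j=b,\tag{1}$$
$$\alpha_i^a=1\iff\text{some }u\in L_i\text{ has }[u]=a.\tag{2}$$

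Statement (2) holds at level 0. Let $i\ge1$. For $j=i$, statement (1) follows directly from (2) at level $i-1$.

For $j<i$, the term $\alpha_{i-1}^{a'}\wedge\beta_{i-1}^{a'}(j,b)$ is true exactly when there are $v\in L_{i-1}$ and $v'\in C_{i-1}$ with $[v]=[v']=a'$ and $v'_j=b$. Injectivity forces $v=v'$. This proves (1).

If no candidate in $C_i$ has residue $a$, then (1) gives $\alpha_i^a=0$. Otherwise there is exactly one such candidate $u$. By (1), the gates $\beta_i^a$ carry exactly the values of the literals under $u$. Hence $\alpha_i^a=T_i(u,X)$, which proves (2).

Since $L_n=\emptyset$, statement (2) gives $H_p(X)=0$. ∎

### 3.2 Creating a gap

Let $\varphi$ be a 3-CNF of length at most $n$, with variables among $u_1,\dots,u_n$. Take $K,\Gamma,D,M$ as in Theorem A, with $M\ge2$.

**Lemma 6.** In time $\mathrm{poly}(n,K)$, one can construct a monotone circuit $B$ with $M$ inputs such that $\mathrm{wt}(B)\le nD$ if $\varphi$ is satisfiable, and $\mathrm{wt}(B)\ge M/2$ otherwise.

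*Proof.* For $u\in\{0,1\}^i$, put $\Gamma(u)=\{\Gamma(u0^{n-i},d):d\in[D]\}$. Let $T_i$ test whether $\Gamma(u)\subseteq X$, using
$$\bigwedge_{d\in[D]}\ \bigvee_{m\in[M]}\Bigl(x_m\wedge\mathbf 1\bigl\{\Gamma(u0^{n-i},d)=m\bigr\}\Bigr).$$
For $i=n$, add the conjunct $\varphi(u)$.

Each indicator has a Boolean circuit of size $\mathrm{poly}(n)$ that depends only on $u$. De Morgan's laws move its negations to the inputs, at most doubling its size. So the tests have the form required by Lemma 5.

Let $H$ be the circuit from that lemma, and put
$$B=H\vee(x_1\wedge\dots\wedge x_M).$$
Since $L_1(\emptyset)=\emptyset$, we have $B(\emptyset)=0$. Also $B([M])=1$. Thus $B$ is nonconstant, and its constants can be removed by propagation. We keep all $M$ input nodes.

Suppose $w$ satisfies $\varphi$. Let $X$ be the union of $\Gamma(u)$ over the nonempty prefixes $u$ of $w$. Then $|X|\le nD$ and $w\in L_n(X)$, so $B(X)=1$.

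Suppose $\varphi$ is unsatisfiable and $|X|<M/2$. Then $L_n(X)=\emptyset$. For each $i\ge1$, the strings $u0^{n-i}$ with $u\in L_i(X)$ are distinct and have all their neighbours in $X$. Theorem A gives $|L_i(X)|<K$. Hence $H(X)=0$, and so $B(X)=0$. ∎

### 3.3 Making the gap nearly linear in the size

Put $B^{(1)}=B$. Obtain $B^{(t+1)}$ from $B$ by replacing each input with its own disjoint copy of $B^{(t)}$.

**Lemma 7.** Let $B$ be a monotone circuit with $M\ge2$ inputs, size $S$ and weight $k$. Then
$$M^t\le|B^{(t)}|\le SM^t,\qquad \mathrm{wt}(B^{(t)})=k^t,\qquad \mathrm{cert}(B^{(t)})\le tSk^t.$$

*Proof.* The circuit $B^{(t)}$ has $M^t$ inputs and at most $S(1+M+\dots+M^{t-1})\le SM^t$ nodes.

An assignment satisfies $B^{(t+1)}$ exactly when the copies it satisfies form a satisfying set of $B$. The copies have disjoint inputs, so weights multiply.

Finally, take the nodes of $B$ that are true under a satisfying set of size $k$, and add certificates in the corresponding $k$ copies. This gives $\mathrm{cert}(B^{(t+1)})\le S+k\cdot\mathrm{cert}(B^{(t)})$. The last bound follows because $k\ge1$. ∎

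**Proof of Theorem 4.** We reduce from 3SAT and may assume that $n$ is large. Let $t$ be an integer with $2c\le t\le\sqrt n$. Choose a power of two $K$ with $n^t\le K<2n^t$. Then $K\le 2^n$ and
$$n^{t/2}\le M\le4n^{t+c}.$$

Take $B$ from Lemma 6. Its size is $S=n^{O(t)}$, with an absolute constant in the exponent. Let $F=B^{(t)}$ and $N=|F|$. The construction takes time $n^{O(t^2)}$, and $N\ge n^{t^2/2}$.

By Lemmas 6 and 7, there is an absolute constant $C$ such that
$$\begin{aligned}
\varphi\text{ satisfiable}&\ \Longrightarrow\ \mathrm{cert}(F)\le tS(nD)^t\le n^{Ct},\\
\varphi\text{ unsatisfiable}&\ \Longrightarrow\ \mathrm{wt}(F)\ge(M/2)^t\ge\frac{N}{2^tS}\ge\frac N{n^{Ct}}.
\end{aligned}\tag{3}$$
Now $n^{Ct}\le N^{2C/t}$. Any constant $t\ge\max(2c,2C/\varepsilon)$ proves the theorem. ∎

## 4. Proofs in EL

Let $F$ be a monotone circuit with output $o$. Given concept names $G_v$ indexed by its nodes, define a TBox $\mathrm{Gates}(G)$ as follows. For each gate $g$ with children $u,v$, it contains

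- $G_u\sqcap G_v\sqsubseteq G_g$, if $g$ is an AND gate;
- $G_u\sqsubseteq G_g$ and $G_v\sqsubseteq G_g$, if $g$ is an OR gate.

Processing a certificate from the inputs upward, using $R_\sqcap^+$ and $R_\sqsubseteq$, gives the following fact.

**(∗)** If $Z$ is a certificate and $C\sqsubseteq G_x$ has been derived for every input $x\in Z$, then $C\sqsubseteq G_o$ can be derived with $O(|Z|)$ further sentences.

**Proof of Theorem 2.** Let
$$\mathcal T=\mathrm{Gates}(G)\cup\{A\sqsubseteq G_x:x\text{ an input}\},\qquad\eta=(A\sqsubseteq G_o).$$
The size of $\mathcal T$ is $\Theta(|F|)$. By (∗), there is a proof, and hence a justification, of size $O(\mathrm{cert}(F))$.

Suppose $\mathcal J\subseteq\mathcal T$ entails $\eta$. Put $X=\{x:(A\sqsubseteq G_x)\in\mathcal J\}$. Consider the one-element interpretation in which $A$ holds, and $G_v$ holds exactly when $v$ is true under $X$. It is a model of $\mathcal J$, so $G_o$ holds. Therefore $|\mathcal J|\ge|X|\ge\mathrm{wt}(F)$.

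For resolution, read $\mathcal T$ as Horn clauses and add $A$ and $\neg G_o$. A certificate $Z$ gives a unit resolution refutation of size $O(|Z|)$. The same interpretation shows that every unsatisfiable subset has at least $\mathrm{wt}(F)$ clauses.

All assertions follow from Theorem 4 with $\varepsilon/3$ in place of $\varepsilon$. ∎

For the quadratic gap, we use roles to force a proof to evaluate the circuit many times.

**Lemma 8.** From $F$ one can construct in polynomial time an EL TBox $\mathcal T$ of size $\Theta(|F|)$ and a consequence $\eta$ such that
$$\mathrm{wt}(F)^2\le\mathrm{opt}(\mathcal T,\eta)\le O(\mathrm{cert}(F)^2).$$

*Proof.* Use two families of names, $O_v$ and $I_v$, for an outer and an inner copy of $F$. The TBox contains $\mathrm{Gates}(O)$, $\mathrm{Gates}(I)$, and the following axioms for every input $x$ and every input $y$:
$$A\sqsubseteq\exists r_x.B_x,\qquad\exists r_x.I_o\sqsubseteq O_x,\qquad B_x\sqsubseteq P,\qquad B_x\sqsubseteq Q,$$
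$$P\sqsubseteq U_y,\qquad Q\sqsubseteq V_y,\qquad U_y\sqcap V_y\sqsubseteq I_y.$$
Each axiom has only one index, so the size is $\Theta(|F|)$. The goal is $\eta=(A\sqsubseteq O_o)$.

*Upper bound.* Let $Z$ be a certificate. For inputs $x,y\in Z$, derive $B_x\sqsubseteq I_y$ in constantly many steps. For each input $x\in Z$, use (∗) to obtain $B_x\sqsubseteq I_o$. Then derive $A\sqsubseteq\exists r_x.I_o$ and $A\sqsubseteq O_x$. A final use of (∗) gives $\eta$. The total is $O(|Z|^2)$ sentences.

*Lower bound.* Fix a proof $\Pi$ of $\eta$, and define
$$X=\{x:B_x\sqsubseteq I_o\text{ occurs in }\Pi\},\qquad Y_x=\{y:B_x\sqsubseteq U_y\sqcap V_y\text{ occurs in }\Pi\}.$$
We show that $X$ satisfies $F$, and that $Y_x$ satisfies $F$ for every $x\in X$. Then $\Pi$ has at least $\sum_{x\in X}|Y_x|\ge\mathrm{wt}(F)^2$ vertices.

Say that $C\sqsubseteq E$ *respects* a set $\mathcal S$ of concepts if $C\in\mathcal S$ implies $E\in\mathcal S$. Suppose $\mathcal S$ contains $\top$ and both conjuncts of each conjunction in $\mathcal S$. Then $R_0,R_\top,R_\sqsubseteq$ and $R_\sqcap^-$ preserve this property. To show by induction that all of $\Pi$ respects such a set, it remains to check the axioms, $R_\sqcap^+$ and $R_\exists$.

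For $G\in\{O,I\}$, let $\mathrm{True}(G,Y)$ consist of the names $G_v$ with $v$ true under $Y$, and the subconcepts $G_u\sqcap G_v$ with both $u$ and $v$ true under $Y$.

*Step 1: $X$ satisfies $F$.* Put
$$\mathcal S=\{\top,A\}\cup\{\exists r_x.B_x:\text{all }x\}\cup\{\exists r_x.I_o:x\in X\}\cup\mathrm{True}(O,X).$$
All axioms respect $\mathcal S$. Every conjunction that is a subconcept of $\mathcal T$ and has both conjuncts in $\mathcal S$ belongs to $\mathcal S$. This handles $R_\sqcap^+$.

Consider an application of $R_\exists$ in $\Pi$ with premises $C\sqsubseteq\exists r_x.D$ and $D\sqsubseteq E$, where $C\in\mathcal S$. The subconcept restriction gives $D,E\in\{B_x,I_o\}$. If $E=B_x$, then $\exists r_x.E\in\mathcal S$ by definition. If $E=D$, this holds by induction. Otherwise the second premise is $B_x\sqsubseteq I_o$, so $x\in X$ and again $\exists r_x.E\in\mathcal S$.

Thus $A\sqsubseteq O_o$ respects $\mathcal S$. It follows that $O_o\in\mathcal S$, so $X$ satisfies $F$.

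*Step 2: $Y_x$ satisfies $F$ for $x\in X$.* Put
$$\mathcal S_x=\{\top,B_x,P,Q\}\cup\{U_y,V_y:\text{all }y\}\cup\{U_y\sqcap V_y:y\in Y_x\}\cup\mathrm{True}(I,Y_x).$$
All axioms respect $\mathcal S_x$. The set contains no existential restriction. By induction, the first premise of an $R_\exists$ step therefore has its left side outside $\mathcal S_x$, and so does the conclusion.

The only nontrivial case of $R_\sqcap^+$ has conclusion $C\sqsubseteq U_y\sqcap V_y$ with $C\in\mathcal S_x$. If $C=B_x$, then $y\in Y_x$, as required. If $C=U_y\sqcap V_y$, there is nothing to show.

Soundness excludes every other $C\in\mathcal S_x$. To see this, take a one-element interpretation with empty roles. Let its true names be all the $I_v$, together with one of the following sets:

- $P$ and all the $U$-names;
- $Q$ and all the $V$-names;
- $U_{y'}$ and $V_{y'}$, for a single $y'\ne y$.

Each such interpretation is a model of $\mathcal T$ in which $U_y\sqcap V_y$ fails. Every remaining $C$ holds in one of them.

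Thus $B_x\sqsubseteq I_o$ respects $\mathcal S_x$, and $Y_x$ satisfies $F$. ∎

**Theorem 1** follows from Lemma 8 and Theorem 4, again with $\varepsilon/3$ in place of $\varepsilon$. ∎

## 5. Proofs in ELI

### 5.1 Simulating an exponentially large circuit

A *description* consists of a Boolean circuit $\Delta$, with $z$ inputs and arbitrary binary gates, and a root $o\in\{0,1\}^z$. Given $v\in\{0,1\}^z$, the circuit outputs:

- a type, AND, OR or input, as three indicator bits;
- two strings $f_0(v),f_1(v)\in\{0,1\}^z$, which are the children of $v$ if its type is AND or OR.

We require that the strings reachable from $o$ form an acyclic monotone circuit $F_\Delta$, whose output $o$ is a gate. The inputs and gates of $\Delta$ are its *wires*, and $|\Delta|$ is their number. Wires $1,\dots,z$ are the inputs.

**Lemma 9.** From a description one can construct in polynomial time an ELI TBox $\mathcal T$ of size $\Theta(|\Delta|)$ and a consequence $\eta$ such that
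$$\mathrm{wt}(F_\Delta)\le\mathrm{opt}(\mathcal T,\eta)\le O\bigl(|\Delta|\cdot\mathrm{cert}(F_\Delta)\bigr).$$
If $\Delta$ has depth $h$ and a path of $m$ OR gates leads from $o$ to an input, then $\eta$ has a tree proof of size $O(mz2^h)$.

*Proof.* The name $W_g^b$ will mean that wire $g$ has value $b$. Write $\mathsf{And},\mathsf{Or},\mathsf{In}$ for the names $W_g^1$ of the three type wires. For all $b,b',d\in\{0,1\}$, the axioms are:

1. $\mathsf{Start}\sqsubseteq W_j^{o_j}$ for $j\le z$.
2. $W_g^b\sqcap W_{g'}^{b'}\sqsubseteq W_e^{b\circ b'}$ for each gate $e=g\circ g'$ of $\Delta$.
3. $W_1^b\sqsubseteq E_1$; $\;E_{j-1}\sqcap W_j^b\sqsubseteq E_j$ for $2\le j\le z$; and $E_z\sqsubseteq\exists r_d.\mathsf{Node}$.
4. $W_g^b\sqsubseteq\forall r_d.W_j^b$, where wire $g$ outputs bit $j$ of $f_d$.
5. $\mathsf{Acc}\sqsubseteq\forall r_d^-.\mathsf{Acc}_d$; $\;\mathsf{Or}\sqcap\mathsf{Acc}_d\sqsubseteq\mathsf{Acc}$; $\;\mathsf{Acc}_0\sqcap\mathsf{Acc}_1\sqsubseteq\mathsf{Both}$; and $\mathsf{And}\sqcap\mathsf{Both}\sqsubseteq\mathsf{Acc}$.
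6. $E_z\sqcap\mathsf{In}\sqsubseteq\mathsf{Acc}$.

The goal is $\eta=(\mathsf{Start}\sqsubseteq\mathsf{Acc})$.

*Upper bounds.* Put $K_o=\mathsf{Start}$. For every other node $v$, put
$$K_v=\mathsf{Node}\sqcap W_1^{v_1}\sqcap\dots\sqcap W_z^{v_z}.$$
Axiom group 1 or CR1 gives $K_v\sqsubseteq W_j^{v_j}$. Then CR2 gives $K_v\sqsubseteq E_z$, and $K_v\sqsubseteq W_g^b$ for the correct value $b$ of each wire $g$.

Suppose $v$ is a gate and $v'=f_d(v)$. Then CR2 gives $K_v\sqsubseteq\exists r_d.\mathsf{Node}$ and $K_v\sqsubseteq\forall r_d.W_j^{v'_j}$ for every $j$. With $z$ applications of CR4 we obtain
$$K_v\sqsubseteq\exists r_d.K_{v'}.\tag{4}$$
By induction from the root, every $K_v$ therefore meets the side conditions of CR1 and CR2.

Now process a certificate from the inputs upward. At an input, axiom 6 gives $K_v\sqsubseteq\mathsf{Acc}$. At a gate, a derived sentence $K_{v'}\sqsubseteq\mathsf{Acc}$ gives $K_{v'}\sqsubseteq\forall r_d^-.\mathsf{Acc}_d$. With (4), CR3 then gives $K_v\sqsubseteq\mathsf{Acc}_d$. After doing this for the children in the certificate, group 5 gives $K_v\sqsubseteq\mathsf{Acc}$. Each certificate node costs $O(|\Delta|)$ sentences.

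For the tree bound, each wire value has a tree proof of size $O(2^h)$. Hence (4) has one of size $O(z2^h)$. Along a path of OR gates, each sentence $K_v\sqsubseteq\mathsf{Acc}$ is used at most once, so these costs add.

*Lower bound.* Fix a proof $\Pi$. Induction on the rules shows two facts about derivable sentences. Every universal restriction in them occurs in $\mathcal T$. Every existential restriction has the form $\exists r_d.L$, where $L$ consists of $\mathsf{Node}$ and names $W_j^b$ with $j\le z$.

Consequently, each CR3 step in $\Pi$ has premises
$$M\sqsubseteq\exists r_d.L,\qquad L\sqsubseteq\forall r_d^-.\mathsf{Acc}_d,$$
with $L$ of this form. Call such an $L$ a *pivot*.

We claim that every pivot contains $W_j^0$ or $W_j^1$ for each $j\le z$. Suppose it contains neither. Take two elements $e',e$, whose only role edge is an $r_d$-edge from $e'$ to $e$. Let $e'$ satisfy no names. Let $e$ satisfy exactly $\mathsf{Node}$, $E_1,\dots,E_{j-1}$, and all $W_g^b$ with $g\ne j$. This is a model of groups 1–6. It violates $L\sqsubseteq\forall r_d^-.\mathsf{Acc}_d$, contradicting soundness.

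Say that $v\in\{0,1\}^z$ *matches* $L$ if $v_j=b$ for every $W_j^b\in L$. By the claim, each pivot is matched by at most one string. Let $X$ be the set of strings of input type that match a pivot. Each pivot is the left side of a sentence in $\Pi$, so $\Pi$ has at least $|X|$ vertices.

Define an interpretation on the domain $\{0,1\}^z$ as follows:

- $\mathsf{Start}$ holds only at $o$, while $\mathsf{Node}$ and all $E_j$ hold everywhere.
- $W_g^b$ holds where wire $g$ has value $b$, and $r_d$ is the graph of $f_d$.
- $\mathsf{Acc}$ is the least set that contains $X$, each AND string with both children in the set, and each OR string with a child in the set.
- $\mathsf{Acc}_d=f_d^{-1}(\mathsf{Acc})$ and $\mathsf{Both}=\mathsf{Acc}_0\cap\mathsf{Acc}_1$.

Call a string *good* if it belongs to $X$ or is not of input type. Groups 1–5 hold everywhere, and axiom 6 holds at every good string.

We show by induction that every sentence of $\Pi$ holds at every good string. Rules CR1, CR2 and CR4 preserve truth at each individual element. For CR3, let $v$ be good and satisfy $M$. By the first premise, $f_d(v)$ satisfies the pivot $L$. It thus matches $L$ and is good. The second premise therefore holds at $f_d(v)$, which gives $v\in\mathsf{Acc}_d$.

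The root is good, so $o\in\mathsf{Acc}$. On the nodes of $F_\Delta$, membership in $\mathsf{Acc}$ is exactly circuit evaluation with the inputs in $X$ set to true. Hence $|X|\ge\mathrm{wt}(F_\Delta)$. ∎

### 5.2 Proof of Theorem 3(a)

Let $\varphi$ be a 3-CNF of length at most $n$ on variables $u_1,\dots,u_n$. The nodes of our circuit are the binary strings $u$ of length at most $2n$, encoded as $0\cdots01u$ with $2n+1$ bits. The root is the empty string, and the children of $u$ are $u0$ and $u1$.

A node is an OR gate if $|u|<n$. It is an input if $|u|=2n$, or if $|u|=n$ and $u$ satisfies $\varphi$. All other nodes are AND gates. This circuit has a description of size $\Theta(n)$ and depth $O(\log n)$, so Lemma 9 gives $N=\Theta(n)$.

If $\varphi$ is satisfiable, a path of $n$ OR gates leads to an input. There is then a tree proof of size $n^{O(1)}$. Otherwise, every satisfying set contains all leaves of an AND tree of depth $n$, so $\mathrm{opt}\ge2^n$. ∎

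Thus, like resolution [5], the ELI calculus admits no proof search in time polynomial in the input and the smallest proof, unless P = NP.

### 5.3 Proof of Theorem 3(b)

Take the verifier of Theorem B for a NExpTime-complete language, and fix an input of length $n$. The verifier uses $R=\mathrm{poly}(n)$ random bits and $\ell=\mathrm{poly}(n)$ queries. By repeating queries, assume that $\ell$ is a power of two. Let $\mathrm{pos}(\rho,j)$ be the position of query $j$ on random string $\rho$. Put $k=\ell2^R$.

**A circuit with a small gap.** Introduce $2k$ variables $y_{\rho,j,b}$. For $a\in\{0,1\}^\ell$, define a set of variables $S(\rho,a)$. If the verifier rejects the answers $a$ on $\rho$, it consists of all variables. Otherwise,
$$S(\rho,a)=\bigcup_{j\in[\ell]}\{y_{\rho',j',a_j}:\mathrm{pos}(\rho',j')=\mathrm{pos}(\rho,j)\}.$$
Let
$$G=\bigwedge_\rho\ \bigvee_a\ \bigwedge_{y\in S(\rho,a)}y.$$

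If a proof string $\pi$ is always accepted, the $k$ variables $y_{\rho,j,\pi(\mathrm{pos}(\rho,j))}$ satisfy $G$. So $\mathrm{wt}(G)\le k$ on yes-instances.

On a no-instance, let $Y$ satisfy $G$. We claim that $|Y|\ge k(1+1/(2\ell))$. This is clear if $Y$ contains all variables. Otherwise, every $\rho$ has accepted answers $a^\rho$ with $S(\rho,a^\rho)\subseteq Y$.

Define $\pi$ at each queried position by choosing one pair $(\rho,j)$ that queries it and using the bit $a_j^\rho$. Then $Y$ contains all $k$ variables $y_{\rho,j,\pi(\mathrm{pos}(\rho,j))}$. At least $2^R/2$ strings $\rho$ reject $\pi$. For each of them, some $a_j^\rho$ differs from $\pi(\mathrm{pos}(\rho,j))$, and $y_{\rho,j,a_j^\rho}$ is an additional member of $Y$. These members are distinct, which proves the claim.

**A short description of $G^{(t)}$.** Index the variables by strings of length $m=R+\log_2\ell+1$. Realize $G$ as a complete binary tree of depth $h=R+\ell+m$, whose gate types depend only on the level. Identify the leaf $(\rho,a,y)$ with the variable
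$$\lambda(\rho,a,y)=\begin{cases}y&\text{if }y\in S(\rho,a),\\y_{\rho,1,a_1}&\text{otherwise.}\end{cases}$$
This is correct because $y_{\rho,1,a_1}\in S(\rho,a)$. The function $\lambda$ is computable in polynomial time, and $|G|\le2^{h+1}$.

A gate of $G^{(t)}$ is a sequence of fewer than $t$ variables, together with a binary path of length less than $h$. An input is a sequence of $t$ variables, with the empty path. Store the sequence in a shift register of $t$ blocks, each with $m$ bits and an occupancy flag. Unused blocks are zero. Store the path in $h+1$ bits as in Section 5.2.

To compute a child, append a bit to the path. If the path reaches length $h$, shift its $\lambda$-value into the register and reset the path. The type is determined by the last occupancy flag and the path length.

This gives a description with $t\le|\Delta|\le t\cdot\mathrm{poly}(n)$. It describes the part of $G^{(t)}$ reachable from the output, which has the same weight and certificate size as $G^{(t)}$.

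**The gap.** Apply Lemmas 7 and 9. On yes-instances, for an absolute constant $C_0$,
$$\mathrm{opt}\le q:=C_0\,|\Delta|\,t\,2^{h+1}k^t.$$
On no-instances,
$$\mathrm{opt}\ge k^t\bigl(1+\tfrac1{2\ell}\bigr)^t\ge k^t\,2^{t/(2\ell)}.$$
Choose $t=n^s$ for a sufficiently large constant $s$. Since $N\le t\cdot\mathrm{poly}(n)$, all sufficiently large no-instances satisfy
$$\log_2(\mathrm{opt}/q)\ge\frac t{2\ell}-h-O(\log(tn))\ge\frac t{4\ell}\ge N^{1-\varepsilon}.$$
The TBox and the binary representation of $q$ are computable in polynomial time. ∎

## 6. Two remarks

**A sharper gap.** In (3), take $t=\lceil(\log n)^a\rceil$ for a constant $a>0$. The reduction then runs in quasipolynomial time, with
$$\log N=\Theta((\log n)^{2a+1}),\qquad\log n^{Ct}=O((\log n)^{a+1}).$$
Fix $\delta>0$ and take $a$ large. Unless NP has quasipolynomial-time algorithms, no polynomial-time algorithm approximates MMSA within $N/2^{(\log N)^{1/2+\delta}}$. By Lemma 8, the same holds for smallest ELK proofs with the factor $N^2/2^{(\log N)^{1/2+\delta}}$.

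**Scope.** Lemma 5 uses shared gates and unbounded depth. We make no claim about MMSA for formulas or for circuits of constant depth. At every fixed depth, an $N^{1-\Omega(1)}$-approximation exists [9].
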